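\documentclass{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\def\gr{\mathrm{gr}}
\def\IH{\mathit{IH}}
\def\F{\mathbb{F}}
\def\G{\mathbb{G}}
\def\L{\mathbb{L}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\SS{\mathbb{S}}
\def\V{\mathbb{V}}
\def\W{\mathbb{W}}
\def\Z{\mathbb{Z}}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\cQ{\mathcal{Q}}
\def\cT{\mathcal{T}}
\def\ocM{\overline{\mathcal{M}}}

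\title[Moduli of stable curves in degrees at most twenty]{The cohomology of moduli spaces of stable curves\\ in degrees at most twenty}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for all $g$ and $n$ and all $k\le 20$, the only irreducible Galois representations in $H^k(\ocM_{g,n})$ are those predicted by the classification of Chenevier and Lannes. This was known for $k\le 15$, and for odd $k\le 9$ it is the vanishing theorem of Bergstr\"om, Faber, and Payne. It follows that $H^k(\ocM_{g,n})$ is pure Tate for even $k\le 20$, and that $H^{p,q}(\ocM_{g,n})$ vanishes when $0<|p-q|<11$ and $p+q\le 18$. Both bounds are optimal. The proof uses the hard Lefschetz theorem to confine the base cases of an induction to Brill--Noether loci.
\end{abstract}

\maketitle

\section{Introduction}

The rational cohomology of $\ocM_{g,n}$ vanishes in degrees $1$, $3$, and $5$, by a theorem of Arbarello and Cornalba \cite{AC}, and in degrees $7$ and $9$, by a theorem of Bergstr\"om, Faber, and Payne \cite[Theorem~1.1]{BFP}. Vanishing fails in degree $11$, where the cusp form of weight $12$ contributes to $H^{11}(\ocM_{1,11})$. What is expected to persist is the reason for the vanishing: only a short list of Galois representations should occur in low degrees, and none of them has odd weight less than $11$. Canning, Larson, and Payne confirmed this through degree $15$ \cite{CLP1,CLP2}. We prove it through degree $20$.

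Let $\L=\Q_\ell(-1)$. For $w\in\{12,16,18,20\}$, let $S[w]$ be the $2$-dimensional $\ell$-adic representation attached to the cusp form of weight $w$ for $\mathrm{SL}_2(\Z)$. Let $S[6,8]$ be the $4$-dimensional representation attached to the Siegel cusp form of weight $\Sym^6\otimes\det^8$ for $\mathrm{Sp}_4(\Z)$. Its Hodge--Tate weights are $0,6,13,19$.

\begin{theorem}\label{thm:main}
For all $g$ and $n$ and all $k\le 20$, every irreducible constituent of $H^k(\ocM_{g,n})$ has the form $\L^a\otimes M$, where $a\ge0$ and $M$ is one of
\begin{equation}\label{eq:list}
1,\quad S[12],\quad S[16],\quad S[18],\quad S[20],\quad S[6,8].
\end{equation}
\end{theorem}

\noindent In the five new degrees, the possible constituents are as follows.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{|l||l|}
\hline
k=16,18,20 & \L^{k/2}\\ \hline
k=17 & \L^3S[12],\ \ \L S[16],\ \ S[18]\\ \hline
k=19 & \L^4S[12],\ \ \L^2S[16],\ \ \L S[18],\ \ S[20],\ \ S[6,8]\\ \hline
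\end{array}
\]

\begin{corollary}\label{cor:hodge}
For all $g$ and $n$:
\begin{enumerate}[(i)]
\item the Hodge structure $H^k(\ocM_{g,n})$ is pure Tate for even $k\le 20$;
\item $H^{p,q}(\ocM_{g,n})=0$ whenever $0<|p-q|<11$ and $p+q\le 18$.
\end{enumerate}
The bounds $20$ and $18$ cannot be improved.
\end{corollary}

\noindent For odd $p+q\le 9$, part (ii) is the theorem of \cite{BFP}. The groups $H^{13}$ and $H^{15}$ have been studied in detail in \cite{CLPW1,BIKL}. Beyond degree $15$, the necessary base cases were missing, as explained in \cite[\S4]{Lar}, and results for all $g$ and $n$ concerned holomorphic forms \cite{Fon,CLPW2}. Theorem~\ref{thm:main} also supplies the hypothesis under which Bergstr\"om and Faber computed $H^\bullet(\ocM_{3,n})$ for $n\le14$ \cite{BF}; for $n\le 11$ this is \cite{CLP2}.

\begin{remark}
Chenevier and Lannes showed that there are exactly eleven algebraic cuspidal automorphic representations of the groups $\mathrm{PGL}_m$ of conductor $1$ and motivic weight at most $22$ \cite[Theorem~F]{ChL}. The list \eqref{eq:list} corresponds to those of weight at most $20$. The Langlands correspondence predicts an analogue of Theorem~\ref{thm:main} for $k=21$ and $22$ as well, and we do not prove those two cases. Degree $21$ includes the middle cohomology of $\ocM_{3,15}$, which the methods used here do not reach.
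\end{remark}

In even degrees the proof also produces algebraic cycles.

\begin{theorem}\label{thm:cycles}
For all $g$ and $n$ and all even $k\le 18$, the rational homology group $H_k(\ocM_{g,n})$ is spanned by classes of algebraic cycles.
\end{theorem}

\noindent For $k\le14$ these groups are known to be spanned by tautological classes \cite{CLP2}. We do not show that our cycles are tautological.

\medskip

Our starting point is the Arbarello--Cornalba induction, in the homological form of \cite{CLP2}. It reduces both theorems to the pure weight part of the homology of local systems on $\cM_g$, for $g\le10$. Earlier work treated such base cases by studying all of $\cM_{g,n}$. The main observation here is that most of the moduli space can be discarded. By hard Lefschetz, pure homology below the middle degree is divisible by a power of $\kappa_1$, so it is supported on any locus that supports this power. We choose Brill--Noether loci. Their curves lie on simple surfaces, where many marked points impose independent conditions, and we analyze them by stratifications in the style of Canning and Larson \cite{CL}. Two cases in genus $3$, with $13$ and $14$ marked points, need separate arguments.

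\begin{remark}\label{rem:inputs}
In genus $2$ we use Petersen's computation of the cohomology of local systems on $\cA_2$ \cite{Pet1}, as does \cite{CLP2}. Degrees $19$ and $20$, and only these, use two further results on automorphic forms. One is the Fontaine--Mazur conjecture for $\mathrm{GL}_2$, in the form proved in \cite{Pan}. The other is the formula for Euler characteristics of local systems on $\cA_3$ in Ta\"\i bi's preprint \cite{Tai}. The latter rests on Arthur's endoscopic classification; see \cite{HD} for the weighted fundamental lemma that this requires.
\end{remark}

\section{Inductive argument}\label{sec:induction}

All stacks are quotient stacks of finite type over $\Q$, with their reduced structure. Cohomology is \'etale cohomology over $\overline\Q$ with coefficients in $\overline\Q_\ell$, and cycles are taken over $\overline\Q$. The characteristic polynomials of Frobenius on $H^k(\ocM_{g,n})$ do not depend on $\ell$, so it is enough to treat one prime. We choose $\ell\ge5$ so large that $H^\bullet(\ocM_{3,13})$ is crystalline at $\ell$.

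The \emph{pure homology} of $X$ is the lowest weight part of its Borel--Moore homology. More generally, for a local system $\W$ that is pure of weight $n$, we put
\[
P_k(X):=\big(\gr^W_kH^k_c(X)\big)^\vee,\qquad P_j(X,\W):=\big(\gr^W_{j+n}H^j_c(X,\W)\big)^\vee .
\]
When $X$ has infinite stabilizers, these groups are defined by approximation, as in \cite{EG}. Pure homology satisfies the K\"unneth formula. For $Z\subset X$ closed, the weight bounds give an exact sequence
\begin{equation}\label{eq:excision}
P_j(Z,\W)\to P_j(X,\W)\to P_j(X\smallsetminus Z,\W)\to0 .
\end{equation}
Pushforward along a representable proper surjection is surjective on pure homology, because \eqref{eq:excision} and Noetherian induction reduce this to finite \'etale covers.

Let $\pi\colon\cC\to\cM_g$ be the universal curve, $\cC^n$ its $n$th fiber power, and $\V=R^1\pi_*\overline\Q_\ell$. The relative K\"unneth projectors of $\pi$ are algebraic \cite[\S5]{PTY}. They split $P_k(\cC^n)$ into a sum of Tate twists of the groups
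\begin{equation}\label{eq:kunneth}
P_{k-a-2b}(\cM_g,\V^{\otimes a}),\qquad a,b\ge0,\quad a+b\le n,
\end{equation}
and the same holds after any base change $Z\to\cM_g$. We thus regard $P_j(Z,\V^{\otimes n})$ as a summand of $P_{j+n}(\cC_Z^n)$. The locus of curves with rational tails is open in $\ocM_{g,n}$ and maps properly onto $\cC^n$. Hence
\begin{equation}\label{eq:sub}
P_j(\cM_g,\V^{\otimes n})^\vee\subset H^{j+n}(\ocM_{g,n}).
\end{equation}

\begin{definition}
A summand of $P_k(X)$ is \emph{admissible} if its irreducible constituents are Tate twists of the representations \eqref{eq:list} and if, in case $k$ is even and at most $18$, it is spanned by cycle classes.
\end{definition}

For a Deligne--Mumford stack, the Hodge--Tate weights of $H^k_c$ lie between $0$ and $k$. So a nonzero admissible group of odd degree has degree at least $11$, and the inequality $a\ge0$ in Theorem~\ref{thm:main} is automatic. The base cases of the induction are the following.

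\begin{proposition}\label{prop:base}
For $g\ge2$ and $j+n\le20$, the group $P_j(\cM_g,\V^{\otimes n})$ is admissible.
\end{proposition}

\begin{proof}[Proof that Theorems~\ref{thm:main} and \ref{thm:cycles} follow from Proposition~\ref{prop:base}]
We first check that $P_k(\cM_{g,n})$ is admissible for $k\le20$. For $g\ge2$ it is a quotient of $P_k(\cC^n)$, and \eqref{eq:kunneth} applies. The space $\cM_{0,n}$ is open in an affine space. The space $\cM_{1,n}$ is open in a fiber power of the universal elliptic curve. By Eichler--Shimura, $P_j(\cM_{1,1},\Sym^a\V)$ vanishes unless $j=1$, when it is dual to the representation attached to cusp forms of weight $a+2$, or $(j,a)=(2,0)$. The summands with $a=0$ correspond to monodromy invariant classes on a fiber, and these are polynomials in divisor classes.

Each stratum of $\ocM_{g,n}$ is a finite quotient of a product $\prod_v\cM_{g_v,n_v}$. In a nonzero K\"unneth component of degree at most $20$, at most one factor has odd degree, and the factors of even degree have only Tate constituents. So these components are admissible, and we conclude by \eqref{eq:excision}.
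\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:base} for $g=2$]
The group vanishes for $j<3$, since the coarse space of $\cM_2$ is affine. It vanishes for odd $n$, since the hyperelliptic involution acts on $\V$ by $-1$. So we may assume $n\le16$. The stack $\cM_2$ is open in $\cA_2$. By \cite[Theorem~2.1]{Pet1}, the constituents of $H_c^\bullet(\cA_2,\V_{a,b})$ are Tate twists of $1$, of representations attached to cusp forms for $\mathrm{SL}_2(\Z)$, and of those attached to Siegel cusp forms of weight $\Sym^{a-b}\otimes\det^{b+3}$. For $a+b\le16$, the only such Siegel eigenform that is not a Saito--Kurokawa lift has $(a,b)=(11,5)$, and it gives $S[6,8]$; see \cite[\S4.4]{BF}. The statement on cycles follows from \eqref{eq:sub}, because the even cohomology of $\ocM_{2,n}$ is tautological for $n<20$ \cite[Theorem~3.8]{Pet2}.
\end{proof}

\section{Reduction to special curves via hard Lefschetz}\label{sec:lefschetz}

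From now on $g\ge3$. The following proposition plays the role that the affineness of $\cM_2$ plays in \cite{PT}.

\begin{proposition}\label{prop:lefschetz}
Let $Z\subset\cM_g$ be closed, and suppose that $\kappa_1^c$ vanishes in $H^{2c}(\cM_g\smallsetminus Z)$. Then
\[
P_j(Z,\V^{\otimes n})\to P_j(\cM_g,\V^{\otimes n})
\]
is surjective for all $n$ and all $j\le 3g-3-c$.
\end{proposition}

\begin{proof}
Put $U=\cM_g\smallsetminus Z$, which we may assume nonempty, and $\W=\V^{\otimes n}$. The intersection complex of $\W$ on $\ocM_g$ is pure, so its cohomology on $\ocM_g\smallsetminus U$ in degree $j-1$ has weights less than $j+n$. Therefore the natural map
\begin{equation}\label{eq:IH}
\gr^W_{j+n}H^j_c(U,\W)\to \IH^j(\ocM_g,\W)
\end{equation}
is injective. The class $\kappa_1$ is ample on the coarse space of $\ocM_g$. By hard Lefschetz \cite{BBD}, multiplication by $\kappa_1^{3g-3-j}$ is injective on the target of \eqref{eq:IH}. It is zero on the source, because $H_c^\bullet(U,\W)$ is a module over $H^\bullet(U)$ and $3g-3-j\ge c$. Thus $P_j(U,\W)=0$, and \eqref{eq:excision} gives the result.
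\end{proof}

Let $\cM^r_{g,d}\subset\cM_g$ be the closed locus of curves with a $g^r_d$, and let $\cH_g=\cM^1_{g,2}$.

\begin{corollary}\label{cor:support}
The group $P_j(\cM_g,\V^{\otimes n})$ vanishes for $j\le 2g-2$. It is a quotient of $P_j(Z,\V^{\otimes n})$ in each of the following cases:
\begin{enumerate}[(a)]
\item $j=2g-1$ and $Z=\cH_g$, so that the group vanishes if $n$ is odd;
\item $j\le 3g-4$ and $Z$ is closed and contains a divisor;
\item $g=10$, $j\le20$, and $Z=\cM^1_{10,5}$.
\end{enumerate}
\end{corollary}

\begin{proof}
The tautological ring $R^\bullet(\cM_g)$ vanishes above degree $g-2$, and in degree $g-2$ it is spanned by $[\cH_g]$ \cite{Loo}. This gives the first assertion and (a).

The rational Picard group of $\cM_g$ is spanned by $\kappa_1$ \cite{AC}. A nonempty effective divisor has nonzero class, because the boundary of the Satake compactification has codimension $2$. This gives (b).

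The ring $R^\bullet(\cM_{10})$ is Gorenstein with socle in degree $8$, and the $\kappa$ classes satisfy no relations in degrees at most $3$ \cite{Fab}. In particular $R^7$ has dimension $1$. The class $\beta=[\cM^1_{10,5}]$ is a nonzero combination of $\kappa_1^2$ and $\kappa_2$ \cite{Tar}, so $\kappa_1\beta\ne0$. Choose $\alpha\in R^5$ with $\kappa_1\beta\alpha\ne0$. Then $\beta\alpha$ spans $R^7$, so $\kappa_1^7$ vanishes outside $\cM^1_{10,5}$. This gives (c).
\end{proof}

\section{Stacks with simple pure homology}\label{sec:types}

We now set up the bookkeeping for the loci in Corollary~\ref{cor:support}. It is modeled on the use of the Chow--K\"unneth generation property in \cite{CL,CLP2}.

\begin{definition}
A stack $X$ has \emph{type T} if $P_\bullet(X)$ is spanned by cycle classes. It has \emph{type E} if this holds in even degrees, and every constituent in odd degrees is a Tate twist of $S[12]$.
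\end{definition}

\noindent Type T implies type E, and type T can be checked over $\overline\Q$.

\begin{lemma}\label{lem:permanence}
Each of the two types passes:
\begin{enumerate}[(i)]
\item to open substacks, and from the strata of a stratification to the whole;
\item to images of representable proper morphisms;
\item to products with a stack of type T;
\item in both directions along affine bundles, Grassmann bundles, and torsors under split connected linear groups.
\end{enumerate}
Moreover, if $H\subset G$ are linear algebraic groups and $F$ is an $H$-variety of type T, then $[F/H]$ and $G\times^HF$ have type T.
\end{lemma}

\begin{proof}
Parts (i)--(iii) follow from the properties recalled in \S\ref{sec:induction}. For affine bundles, (iv) is homotopy invariance, and for Grassmann and flag bundles it is the Leray--Hirsch theorem. For a $\G_m$-torsor $X\to Y$, pullback is surjective on Chow groups, and up to twists there is an exact sequence
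\[
P_{k+2}(Y)\xrightarrow{c_1}P_k(Y)\to P_{k+2}(X)\to0 .
\]
This gives one direction at once, and the other by descending induction on $k$. A torsor under a split connected group factors into affine bundles, $\G_m$-torsors, and a flag bundle. For the last statement, work over $\overline\Q$, divide $F$ or $G\times F$ by the identity component of $H$ using (iv), and then apply (ii).
\end{proof}

\begin{lemma}\label{lem:elliptic}
Let $\cE_d$ be the stack of smooth curves of genus $1$ with a line bundle of degree $d\ge1$. For $m\le11$, the $m$th fiber power of its universal curve has type E.
\end{lemma}

\begin{proof}
The line bundle $\cO(d\cdot0)$ defines a finite surjection $\cM_{1,1}\times B\G_m\to\cE_d$. By Lemma~\ref{lem:permanence}, we may replace $\cE_d$ by $\cM_{1,1}$. Now use the description of genus $1$ in \S\ref{sec:induction}. Only $\Sym^a\V$ with $a\le11$ occurs, so the only cusp form that contributes has weight $12$.
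\end{proof}

\begin{definition}
For a morphism $Z\to\cM_g$, put $Z_n=Z\times_{\cM_g}\cM_{g,n}$. We say that $Z$ is \emph{$n$-good} if $Z_m$ has type E for all $m\le n$.
\end{definition}

If $Z$ is $n$-good then $\cC_Z^n$ has type E, since it is stratified by copies of the $Z_m$. Hence $P_j(Z,\V^{\otimes n})$ is admissible for all $j$.

We say that $Y$ is \emph{linear over} $B$ if it is open in an affine, projective, or Grassmann bundle over an open substack of $B$. Both types pass from $B$ to $Y$. In our applications, $B$ parametrizes configurations of points and $Y$ parametrizes smooth curves through them. Since independence is an open condition on $B$, it will suffice to check, for each member of $Y$, that the points impose independent conditions on the equations of the curve.

\section{Families of special curves with marked points}\label{sec:families}

Throughout, $D=p_1+\cdots+p_n$ is the divisor of marked points on a smooth curve $C$, and $K$ is the canonical class. If $C$ lies on a smooth rational surface $\Sigma$, the sequence $0\to\cO_\Sigma\to I_D(C)\to\cO_C(C-D)\to0$ shows that
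\begin{equation}\label{eq:independent}
D\text{ imposes independent conditions on }|C|\text{ if }\ n<C^2-(2g-2)=-K_\Sigma\cdot C.
\end{equation}

\subsection{Hyperelliptic, trigonal, and bielliptic curves}
The first two bounds below are those found for Chow rings in \cite{CLh,CL}.

\begin{lemma}\label{lem:special}
The locus $\cH_g$ is $(2g+6)$-good. For $g\ge5$, the locus $\cM^1_{g,3}$ is $(g+7)$-good. For $g\ge6$, the bielliptic locus is $9$-good.
\end{lemma}

\begin{proof}
Write a hyperelliptic curve as $y^2+hy=f$ in the total space $\Sigma$ of $\cO_{\P^1}(g+1)$. The space of such equations is a torsor over $\cH_g$ under the automorphism group of the Hirzebruch surface $\F_{g+1}$. Passing through a point is an affine linear condition on $(h,f)$. Let $A$ be the $g^1_2$. The expressions $hy-f$ make up $H^0(C,(2g+2)A)$, so by Serre duality the conditions imposed by $D$ are independent unless $h^0(D-(g+3)A)>0$. Thus, for $n\le 2g+6$, the pointed space is linear over $\Sigma^n$, apart from the closed locus where $n=2g+6$ and $D\sim(g+3)A$.

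On that locus, $D$ is the transverse intersection of $C$ with a unique curve $R=\{ay=b\}$, where $a$ and $b$ are binary forms of degrees $2$ and $g+3$. Recording $R$ and forgetting $p_n$ shows that the locus is linear over the space of tuples $(R;p_1,\dots,p_{n-1})$ with $R$ reduced and smooth at the $p_i$. Such a curve $R$ is a union of fibers and at most one graph of a rational section. Stratify by the number of fibers, order the fibers, and fix the component containing each $p_i$. The result is open in a vector bundle over a product of projective spaces, so it has type T.

Each Maroni stratum of $\cM^1_{g,3}\smallsetminus\cH_g$ is the quotient of the space of smooth curves in a linear series on a Hirzebruch surface by the connected automorphism group of the surface. Here $C^2=3g+6$, so \eqref{eq:independent} applies for $n\le g+7$.

Write a bielliptic curve as $y^2+hy=f$ in the total space of a line bundle $L$ of degree $g-1$ on a curve of genus $1$. The stack of these data is a vector bundle, with fiber $H^0(L)$, over the stack of bielliptic covers, which is finite over the bielliptic locus. The expressions $hy-f$ make up $H^0(C,2K)$, so $D$ imposes independent conditions for $n\le2g-3$. For $n\le 9$, the pointed stack is therefore linear over a vector bundle on the $n$th fiber power of the universal curve of $\cE_{g-1}$. Apply Lemma~\ref{lem:elliptic}.
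\end{proof}

\subsection{Canonical curves of genus 3, 4, and 5}
The next lemma allows one more marked point than \cite{CL}. For genus $5$, compare \cite{Liu}.

\begin{lemma}\label{lem:canonical}
The stacks $\cM_3$ and $\cM_4$ are $12$-good, and $\cM_5$ is $8$-good.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:special}, we may discard the hyperelliptic curves, and in genus $5$ also the trigonal curves. After passing to a $\mathrm{PGL}_g$-torsor, we have smooth plane quartics, smooth cubic sections of a quadric $Q\subset\P^3$ of rank at least $3$, and smooth intersections of three quadrics in $\P^4$. Put $m=4,3,2$ for $g=3,4,5$, respectively. Then $(m-1)K$ has degree $12$, $12$, $8$.

The divisor $D$ imposes independent conditions on forms of degree $m$ unless $h^0(D-(m-1)K)>0$. Where the conditions are independent, the pointed space is linear over $(\P^{g-1})^n$ for $g=3,5$, and over the space of tuples $(Q;p_1,\dots,p_n)$ for $g=4$. The latter has type T by the last statement of Lemma~\ref{lem:permanence}.

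It remains to treat the locus where $D\sim(m-1)K$. There $D$ is the transverse intersection of $C$ with a unique $E$, which is a plane cubic, a quadric section of $Q$, or a hyperplane, respectively. Any $n-1$ of the points impose independent conditions. So this locus is linear over the space $B$ of tuples $(E;p_1,\dots,p_{n-1})$ with $p_i\in E$, or, for $g=4$, over the $\P^1$-bundle on $B$ that records $Q$.

For $g=5$, the space $B$ has type T. For $g=3,4$ we have $n-1=11$, and the curve $E$ is reduced, because $C$ meets every component transversally. The part of $B$ where $E$ is smooth is a $\mathrm{GL}_g$-torsor over the $11$th fiber power of the universal curve of $\cE_g$, so it has type E. Singular reduced plane cubics, and singular reduced curves cut out by two quadrics in $\P^3$, fall into finitely many projective equivalence classes and have rational components. So the rest of $B$ has type T, by Lemma~\ref{lem:permanence}.
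\end{proof}

\subsection{Plane models in genus 6, 7, and 8}
Let $G$ be the space of morphisms $f\colon C\to\P^2$, with $C$ smooth of genus $g$, that are birational onto a curve of degree $d$. Consider nonincreasing sequences $\mathbf m=(m_1,\dots,m_r)$ of integers $m_i\ge2$ with
\[
\sum m_i(m_i-1)=(d-1)(d-2)-2g,
\]
ordered lexicographically. Let $G_{\mathbf m}\subset G$ be the locus where the singular points of $f(C)$, including infinitely near points, have multiplicities $\mathbf m$.

\begin{lemma}\label{lem:plane}
The union $\bigcup_{\mathbf m'\ge\mathbf m}G_{\mathbf m'}$ is closed, and $G_{\mathbf m}$ is $n$-good for $n<3d-\sum m_i$.
\end{lemma}

\begin{proof}
Let $X_r$ be Kleiman's space of sequences of $r$ point blowups of $\P^2$ \cite{Kle}, so that $X_{r+1}\to X_r$ is the universal blown-up surface. This morphism is smooth and projective. The cohomology of its fibers is generated by the hyperplane class $H$ and the total transforms $E_i$ of the exceptional curves, which are defined globally. By Leray--Hirsch, every $X_r$ has type T.

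Let $\overline Y\subset X_r\times G$ be the closed locus where the total transform of $f(C)$ contains $\sum m_iE_i$. At a point of $\overline Y$, the multiplicities of the successive strict transforms at the centers of blowup form a sequence that is lexicographically at least $\mathbf m$. So the image of $\overline Y$ in $G$, which is closed, lies in $\bigcup_{\mathbf m'\ge\mathbf m}G_{\mathbf m'}$. It contains $G_{\mathbf m}$, since a curve can be resolved by always blowing up a point of largest multiplicity. This proves the first assertion.

The preimage $Y$ of $G_{\mathbf m}$ in $\overline Y$ maps properly onto $G_{\mathbf m}$. On $Y$ the multiplicities at the centers equal $\mathbf m$, so $Y$ is the space of smooth irreducible curves in the linear series $|dH-\sum m_iE_i|$ on the blown-up surfaces. Configurations of $n$ distinct points on these surfaces form an open subset of $X_{r+n}$. By \eqref{eq:independent}, $Y_n$ is linear over $X_{r+n}$ for $n<3d-\sum m_i$.
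\end{proof}

\begin{proposition}\label{prop:678}
The stack $\cM_6$ is $9$-good. The locus $\cM^1_{7,4}$ lies in a closed $7$-good substack of $\cM_7$, and $\cM^2_{8,7}$ lies in a closed $6$-good substack of $\cM_8$.
\end{proposition}

\begin{proof}
Let $N\subset\cM_g$ be the closed locus of hyperelliptic, trigonal, and bielliptic curves. It is $9$-good by Lemma~\ref{lem:special}. For $d\le7$, put
\[
Z^d=\cM^2_{g,d}\smallsetminus(N\cup\cM^2_{g,d-1}).
\]
On a curve in $Z^d$, every $g^2_d$ is base point free. It is also birational, since otherwise it would give a double or triple cover of a conic or a double cover of a cubic. So the space of $g^2_d$'s over $Z^d$, which is proper over $Z^d$, is open in $[G/\mathrm{PGL}_3]$. Since $m_i\le m_i(m_i-1)$, we have
\begin{equation}\label{eq:kappa}
3d-\sum m_i\ \ge\ 3d-(d-1)(d-2)+2g .
\end{equation}
If $Z^d$ is nonempty then $d\ge5$. The right side of \eqref{eq:kappa} is at least $10$ for $d=5,6$, and it equals $7$ for $(g,d)=(8,7)$. By Lemma~\ref{lem:plane}, $N\cup\cM^2_{g,6}$ is $9$-good for $g=6,7,8$, and $N\cup\cM^2_{8,7}$ is $6$-good. Since $\cM^2_{6,6}=\cM_6$, this settles genus $6$ and $8$.

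For $g=d=7$, consider the $g^2_7$'s over $Z^7$ with $m_1\ge3$. They form a closed substack. On it, \eqref{eq:kappa} improves by $m_1(m_1-2)\ge3$, from $5$ to $8$. So its image $Z'$ is closed in $Z^7$ and is $7$-good.

We claim that $N\cup\cM^2_{7,6}\cup Z'$ contains $\cM^1_{7,4}$. Let $A$ be a $g^1_4$ on a curve outside $N\cup\cM^2_{7,6}$. By Riemann--Roch, $h^0(K-2A)=h^0(2A)-2\ge1$ and $h^0(K-A)=4$. Write $K-2A\sim p+R$, with $R$ effective of degree $3$. Then $|K-A-p|$ contains a $g^2_7$ that contains the pencil $|A|+R$. This pencil corresponds to a point of multiplicity at least $3$ on the plane model, so the curve lies in $Z'$.
\end{proof}

\subsection{Curves of gonality at most 5}

\begin{proposition}\label{prop:pentagonal}
For every $g\ge5$, the locus $\cM^1_{g,5}$ is $2$-good.
\end{proposition}

\begin{proof}
Stratify by the gonality $d$. By Lemma~\ref{lem:special}, we may assume $d\in\{4,5\}$. Over the curves of gonality exactly $d$, the stack of degree $d$ covers of $\P^1$ modulo $\mathrm{PGL}_2$ is proper. So it is enough to show that the stack of such covers with $n\le2$ marked points has type T.

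We use the structure theorems of Casnati and Ekedahl \cite{CE,Cas}, formulated for stacks in \cite{LVW}. A cover determines vector bundles $E$ and $F$ on $\P^1$, of ranks $(3,2)$ for $d=4$ and $(4,5)$ for $d=5$, and an embedding $C\subset\P E$. The covers with given splitting types form a locally closed substack $[U/H]$. Here $H$ is a subgroup of $\Aut E\times\Aut F$, and $U$ is open in
\[
H^0(F^\vee\otimes\Sym^2E)\ \ (d=4),\qquad H^0(\textstyle\bigwedge^2F\otimes E\otimes\det E^\vee)\ \ (d=5).
\]
For $d=4$, the curve is the zero locus of $\eta\in U$ in $\Sigma:=\P E$. For $d=5$, the section $\eta$ is a skew $5\times5$ matrix on $\P E$, and $C$ is cut out by its $4\times4$ Pfaffians. The rank of $\eta$ along $C$ is exactly $2$, because $C$ is smooth. Thus $C$ is identified with the set of $(x,W)$ in $\Sigma:=\P E\times_{\P^1}\mathrm{Gr}(2,F)$ such that $\eta(x)\in\bigwedge^2W$. In both cases, containing a given point of $\Sigma$ is a linear condition on $\eta$.

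The group $\mathrm{SL}_2\ltimes(\Aut E\times\Aut F)$ has finitely many orbits on $\Sigma^2$. Indeed, $\mathrm{SL}_2$ has two orbits on $(\P^1)^2$, so we may fix the two images in $\P^1$. Trivialize $\cO(1)$ by a linear form that vanishes at neither. Then $\Aut E$ and $\Aut F$ contain Borel subgroups of general linear groups, acting by constant matrices. A Borel subgroup of $\mathrm{GL}_r$ has finitely many orbits on a product of two Grassmannians \cite{MWZ}.

Over each orbit in $\Sigma^n$, the linear conditions have constant rank. So the space of tuples $(\eta;p_1,\dots,p_n)$ is stratified by open subsets of vector bundles over orbits. By Lemma~\ref{lem:permanence}, it has type T, and so does its quotient by $H$.
\end{proof}

\section{Genus 3 curves with thirteen and fourteen marked points}\label{sec:genus3}

The group $\SS_{13}$ acts on $\cC^{13}$ by permuting the factors. Because $\V$ sits in odd degree, the sign-isotypic part of $P_j(\cM_3,\V^{\otimes13})$ is $P_j(\cM_3,\Sym^{13}\V)$. We treat the other isotypic parts by geometry, and the sign part by an Euler characteristic computation.

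\subsection{Representations other than the sign}
Let $\cQ=\cM_3\smallsetminus\cH_3$, and let $\SS_2$ exchange $p_{12}$ and $p_{13}$.

\begin{lemma}\label{lem:thirteen}
The quotient $\cQ_{13}/\SS_2$ has type E.
\end{lemma}

\begin{proof}
We work with quartics $C\subset\P^2$. The open locus where $h^0(D-3K)=0$ is linear over $(\P^2)^{13}$. On its complement, $D\sim3K+q$ for a unique point $q\in C$.

Suppose $q$ is a marked point, say $q=p_{13}$. Then $p_1+\cdots+p_{12}$ is cut out by a cubic $E$. The points $p_2,\dots,p_{13}$ impose independent conditions on quartics, since their sum is not equivalent to $3K$. So this locus is linear over $B\times\P^2$, where $B$ is the space of type E from the proof of Lemma~\ref{lem:canonical}.

Now suppose $q\notin D$. Let $\cT=T_{\P^2}(-1)$, so that $\cT^\vee=\cT(-1)$. Each nonzero section of $\cT$ has exactly one zero; let $t_q$ be one that vanishes at $q$. It spans a line subbundle $\cO_C(q)\subset\cT|_C$. The groups $H^0(\P^2,\cT(a-4))$ and $H^1(\P^2,\cT(a-4))$ vanish for $a=0,3$, so
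\begin{equation}\label{eq:restrict}
H^0(\P^2,\cT(a))\cong H^0(C,\cT(a)|_C)\qquad\text{for }a=0,3.
\end{equation}
Thus the section of $\cO_C(3K+q)\subset\cT(3)|_C$ with divisor $D$ extends to a section $s$ of $\cT(3)$, unique up to scalars. We have $s(q)\ne0$, so $s$ is not a multiple of $t_q$. Hence the quartic form $s\wedge t_q$ is nonzero, and it is the equation of $C$.

Conversely, suppose that $s(q)\ne0$ and that $s\wedge t_q$ defines a smooth quartic $C$. Then $s|_C$ is a section of $\cO_C(3K+q)$ that does not vanish at $q$. So the quotient of our locus by $\SS_2$ is an open subset of
\[
\{([s],q;p_1,\dots,p_{11}) : s(p_1)=\cdots=s(p_{11})=0\}.
\]
It is linear over $(\P^2)^{12}$, provided that $D'=p_1+\cdots+p_{11}$ imposes independent conditions on $H^0(\cT(3))$. By \eqref{eq:restrict}, it suffices to prove the vanishing of
\[
H^1\big(C,\cT(3)|_C(-D')\big)^\vee=H^0\big(C,\cT|_C(q-p_{12}-p_{13})\big).
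\]
The bundle $\cT|_C(q)$ has Euler characteristic $2$, and its $h^1$ equals $h^0(\cT|_C(-q))=1$. So it has three independent sections, and all its sections come from $H^0(\P^2,\cT)$. No nonzero one vanishes at both $p_{12}$ and $p_{13}$.
\end{proof}

\begin{corollary}\label{cor:nonsign}
The isotypic parts of $P_j(\cM_3,\V^{\otimes13})$ other than the sign part are admissible.
\end{corollary}

\begin{proof}
The hyperelliptic locus contributes nothing, since $13$ is odd. By Lemmas~\ref{lem:canonical} and \ref{lem:thirteen}, the $\SS_2$-invariants of $P_\bullet(\cC_\cQ^{13})$ are admissible. Every irreducible representation of $\SS_{13}$ other than the sign is generated by its $\SS_2$-invariants.
\end{proof}

\subsection{The sign representation}
Put $\IH^j=\IH^j(\ocM_3,\Sym^{13}\V)$. We first describe the stalks of the intersection complex of $\Sym^n\V$. Let $C$ be a stable curve with dual graph $\Gamma$. Let $C_1$ be the space of oriented $1$-chains supported on the nonseparating edges of $\Gamma$, and put $B_\Gamma=C_1/H_1(\Gamma)$.

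\begin{lemma}\label{lem:stalk}
The stalk at $C$ in degree $i$ is $\Sym^{n-i}H^1(C)\otimes\bigwedge^iB_\Gamma\otimes\L^i$.
\end{lemma}

\begin{proof}
Let $V$ be a nearby fiber of $\V$, and let $\delta_e\in V$ be the vanishing cycle of an oriented edge $e$. It is zero exactly when $e$ is separating. The logarithm of the monodromy of $e$ acts on $\Sym^nV$ as $N_e=\delta_e\partial_e$, where $\partial_e$ is the derivation extending $\langle\,\cdot\,,\delta_e\rangle$. By \cite{CKS}, the stalk is computed by the complex with terms $\bigoplus_{|I|=i}(\prod_{e\in I}N_e)\Sym^nV$.

We have $\partial_e\delta_{e'}=0$ for all $e,e'$, and a product of nonzero operators $\partial_e$ is surjective. So the term indexed by $I$ is $(\prod_{e\in I}\delta_e)\Sym^{n-i}V$. This identifies the complex with the Koszul complex $\Sym^{n-\bullet}V\otimes\bigwedge^\bullet(C_1\otimes\L)$ of the map
\[
V\to C_1\otimes\L,\qquad v\mapsto\textstyle\sum_e\langle v,\delta_e\rangle e .
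\]
This map has kernel $H^1(C)$ and cokernel $B_\Gamma\otimes\L$.
\end{proof}

\begin{lemma}\label{lem:parity}
The group $\IH^j$ vanishes for odd $j$.
\end{lemma}

\begin{proof}
By duality we may assume $j\le5$. The group $\IH^j$ is pure of weight $13+j$. We stratify $\ocM_3$ by dual graphs and keep only this weight. The open stratum contributes nothing, by Corollary~\ref{cor:support}. By Lemma~\ref{lem:stalk}, the contribution of a boundary stratum is dual to a subquotient of a sum of twists of groups
\[
\bigotimes_vP_{j_v}(\cM_{g_v,n_v},\Sym^{m_v}\V),\qquad\sum j_v=j-i,\quad\sum m_v=13-i,
\]
where $i\le\dim B_\Gamma\le3$. Suppose that such a group is nonzero. The integers $j_v+m_v$ have an even sum that is at most $18$. By the results for genus at most $2$ in \S\ref{sec:induction}, any odd one is at least $11$. So all of them are even.

At a vertex of genus $1$, this forces $\Sym^{m_v}\V\otimes\V^{\otimes a}$ to have a constant summand for some $a\le n_v-1$. Hence $m_v\le n_v-1$. These numbers $n_v-1$ add up to at most $4$, while $\sum m_v\ge10$. So $\Gamma$ has a vertex $v$ of genus $2$. Then $B_\Gamma=0$, $n_v\le2$, and $m_v=13$, and $j_v\le5$ is odd.

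By \eqref{eq:kunneth}, the factor at $v$ is a quotient of a sum of twists of the groups $P_{j_v-a-2b}(\cM_2,\Sym^{13}\V\otimes\V^{\otimes a})$ with $a\le2$. These vanish unless $a=1$ and the degree is at least $3$, hence equal to $4$. The summands of $\Sym^{13}\V\otimes\V$ have highest weights $(14,0)$, $(13,1)$, and $(12,0)$. But $H^4_c(\cA_2,\V_{\lambda})=0$ whenever $\lambda_1\ne\lambda_2$ \cite[Theorem~2.1]{Pet1}. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:euler}
The Euler characteristic $\sum_j(-1)^j\dim\IH^j$ equals $2$.
\end{lemma}

\noindent We prove this in \S\ref{sec:euler}, and first draw the conclusion.

\begin{proposition}\label{prop:thirteen}
The group $P_j(\cM_3,\V^{\otimes13})$ is admissible for all $j$.
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:parity} and \ref{lem:euler}, $\IH^\bullet$ has total dimension $2$ and lies in even degrees. By hard Lefschetz, it lies in degree $6$. In view of \eqref{eq:IH} and Corollary~\ref{cor:nonsign}, it remains to consider
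\[
\rho=P_6(\cM_3,\Sym^{13}\V)^\vee\subset\IH^6,
\]
which we may assume nonzero. By \eqref{eq:sub}, it is pure of weight $19$, unramified outside $\ell$, and crystalline at $\ell$. A character with the last two properties is a power of $\L$ and has even weight. So $\rho$ is irreducible and equal to $\IH^6$.

The Poincar\'e pairing on $\IH^6$ is alternating, so $\det\rho=\L^{19}$. Thus $\rho$ is odd and has distinct Hodge--Tate weights. For $\ell\ge5$, an irreducible odd geometric $2$-dimensional representation with distinct Hodge--Tate weights is a twist of the representation of a cuspidal eigenform. This is due to Kisin, Emerton, Pan, and others; see \cite{Pan}. The eigenform has level $1$ by local-global compatibility, and it has weight at most $20$. So $\rho$ is a Tate twist of one of the representations $S[w]$ in \eqref{eq:list}.
\end{proof}

\subsection{An Euler characteristic computation}\label{sec:euler}

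We now prove Lemma~\ref{lem:euler}. By Lemma~\ref{lem:stalk}, the graded trace of $\sigma\in\Aut(C)$ on the stalk is the coefficient of $t^n$ in
\[
\Phi(C,\sigma)=\frac{\det(1-t\sigma\mid B_\Gamma)}{\det(1-t\sigma\mid H^1(C))}.
\]
We must integrate $\Phi$ over the stack of pairs $(C,\sigma)$, with respect to the orbifold Euler characteristic, and take the coefficient of $t^{13}$. This works like a point count, with $\sigma$ in place of Frobenius and $q=1$. The stratum of $\Gamma$ contributes an average over $\gamma\in\Aut(\Gamma)$, in which the preimages of the nodes are counted as configurations that $\sigma$ permutes according to $\gamma$.

On a rational component, these counts are the twisted point counts of $\cM_{0,r}$ at $q=1$. They equal $1$ for $r=3$. For the other cycle types that occur, they are:
\[
\begin{array}{|c||ccccc|ccccc|}
\hline
\text{type}&1^4&21^2&2^2&31&4&1^5&2^21&31^2&21^3&32\\ \hline
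\text{count}&-1&1&-1&2&1&2&-2&2&0&0\\ \hline
\end{array}
\]
\[
\begin{array}{|c||cccccccc|}
\hline
\text{type}&1^6&2^3&2^21^2&41^2&3^2&6&21^4&42\\ \hline
\text{count}&-6&4&-2&2&-3&1&0&0\\ \hline
\end{array}
\]

On a component of genus $h\ge1$, the number of configurations is the usual polynomial in the Lefschetz numbers $N_i=2-\Tr(\sigma^i\mid H^1)$. For $h=1$ it is a polynomial in $\tau=\Tr(\sigma\mid H^1)$, which we divide by the polynomial $N_1=2-\tau$ to account for translations; see \cite{Get}. We then apply
\[
\textstyle\int_hf:=\sum_P\mu_h(P)\,f/P .
\]
Here $\mu_h(P)$ is the orbifold Euler characteristic of the stack of smooth curves of genus $h$, pointed if $h=1$, with an automorphism such that $\det(1-t\sigma\mid H^1)=P$. These masses are classical \cite{HZ,Gor}. Actions of order $r$ with quotient of genus $h'$ and $s$ branch points contribute $\chi(\cM_{h',s})/(r\cdot s!)$ times the number of possible monodromy surjections onto $\Z/r$. Let $\phi_r$ be the cyclotomic polynomial normalized by $\phi_r(0)=1$. In genus $1$ and $2$, the mass of each listed polynomial is:
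\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{|c||c|c|c||c|c|c|c|c|c|c|}
\hline
P&\phi_1^2,\phi_2^2&\phi_3,\phi_6&\phi_4&\phi_1^4,\phi_2^4&\phi_5,\phi_{10}&\phi_3^2,\phi_6^2&\phi_3\phi_6&\phi_1^2\phi_2^2&\phi_8&\phi_4^2\\ \hline
\mu&-\frac1{12}&\frac13&\frac12&-\frac1{240}&\frac25&-\frac1{12}&\frac16&\frac1{12}&\frac14&-\frac18\\ \hline
\end{array}
\]
In genus $3$, the polynomials that matter are:
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{|c||c|c|c|c|c|c|c|c|c|}
\hline
P&\phi_1^6&\phi_2^6&\phi_1^4\phi_2^2&\phi_1^2\phi_2^4&\phi_3^3&\phi_1^2\phi_4^2&\phi_2^2\phi_4^2&\phi_3\phi_6^2&\phi_6\phi_{12}\\ \hline
\mu&\frac1{1008}&-\frac1{672}&-\frac1{32}&\frac1{24}&\frac1{18}&\frac18&-\frac1{12}&-\frac16&\frac13\\ \hline
[t^{13}]P^{-1}&8568&-8568&168&-168&-45&8&-8&3&1\\ \hline
\end{array}
\]
The others are $\phi_1^2\phi_3^2$, $\phi_2^2\phi_6^2$, $\phi_4^3$, $\phi_7$, $\phi_{14}$, $\phi_4\phi_8$, $\phi_9$, and $\phi_4\phi_{12}$. For these, $P^{-1}$ has no term in $t^{13}$. We abbreviate
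\[
x=\frac1{1-t},\qquad y=\frac1{1+t},\qquad v=\frac1{1+t^2},\qquad w=\frac1{1+t+t^2},
\]
and divide the stable graphs of genus $3$ into three classes.

\smallskip
\emph{Graphs that remain connected after removing any two edges.} These are the nine dual graphs of plane quartics with at most nodes. Their contributions, up to even power series, are as follows.
\[
\renewcommand{\arraystretch}{1.45}
\begin{array}{|l||l|r|}
\hline
\text{type}&\text{contribution}&[t^{13}]\\ \hline
\text{smooth}&\int_31&8\\ \hline
\text{irreducible, 1 node}&\int_2\frac12\big(N_1(N_1-1)x+(N_2-N_1)y\big)&-41\\ \hline
\text{irreducible, 2 nodes}&\int_1(1-\tau^2)\big(\frac\tau8(x^2+y^2)+\frac12xy-\frac{2+\tau}4v\big)&68\\ \hline
\text{irreducible, 3 nodes}&\frac1{48}\big({-6}x^3+4y^3+18xy^2-12x^2y+12xv-\frac{24}{1-t^3}+\frac8{1+t^3}\big)&-26\\ \hline
\text{line, smooth cubic}&\int_1\big(\frac{\tau^2-\tau}6x+\frac{2+\tau-\tau^2}2y+\frac{\tau^2+2\tau}3(1-t)w\big)&-19\\ \hline
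\text{line, nodal cubic}&\frac1{12}(2x^2-6y^2+4w)&9\\ \hline
\text{two conics}&\frac1{24}\big(x^2+6xy+3y^2+8w+6(1-t)yv\big)&-2\\ \hline
\text{conic, two lines}&\frac18\big({-x}-(1-t)y^2+2(1-t)v\big)&3\\ \hline
\text{four lines}&\frac1{24}\big(12+6(1-t)y+6(1+t)x\big)&0\\ \hline
\end{array}
\]
In the second row, averaging over $\pm\sigma$ gives the coefficients $6020$, $0$, $-10$, $0$, $84$, $0$, $-4$ for the seven genus $2$ columns of the table of masses. For two conics, let $c(\gamma)$ be the twisted count of $\cM_{0,4}$ for $\gamma\in\SS_4$. The automorphism $\gamma$ has count $c(\gamma)^2$. Composing it with the exchange of the components changes the count to $c(\gamma^2)$ and replaces $t$ by $-t$. The entry follows because $c(\gamma)^2-c(\gamma^2)=2$ for all $\gamma$. The last column adds up to $0$.

\smallskip
For the other two classes we need three auxiliary integrals of $\Phi$. By Eichler--Shimura, the integral over $\ocM_{1,1}$ is
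\[
T(t)=\textstyle\int_11+\frac12(x+y)=2-2t^{10}-2t^{14}+O(t^{16}).
\]
Let $a(t)$ be the integral over the curves in $\ocM_{1,2}$ with no separating node. There are three strata, and
\[
a(t)=\textstyle\int_1(1-\tau)+\frac12(y-x)+y=2-2t+2t^9-2t^{10}+2t^{11}+2t^{13}+O(t^{14}).
\]
If $\sigma$ is required to exchange the two marked points, the same three strata give $a(-t)$.

Let $b(t)$ be the integral over the curves in $\ocM_{2,1}$ with no separating node. Placing the marked point at a node multiplies $\Phi$ by $1-t$. So $b(t)$ is the integral of $(N-ft)\Phi$ over unmarked curves with no separating node, where $N$ is the Lefschetz number of $\sigma$ on the curve and $f$ is the number of fixed nodes. There are four strata:
\[
\renewcommand{\arraystretch}{1.45}
\begin{array}{|l||l|r|r|}
\hline
\text{nodes}&\text{contribution}&[t^3]&[t^{13}]\\ \hline
0&\int_2N_1&0&22\\ \hline
1&\int_1\frac12\big((1-\tau)(1-\tau-t)x+(1+\tau)(3-\tau-t)y\big)&-2&-32\\ \hline
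2&\frac18\big(2tx^2+4y-(4-2t)y^2-4xy+4v\big)&3&13\\ \hline
3&\frac1{12}\big((1-3t)x+3(3-t)y+8(1-t)w+3(1-t)y+3\big)&-1&-3\\ \hline
\end{array}
\]
Thus $b(t)$ has no terms in $t^3$ or $t^{13}$.

\smallskip
\emph{Graphs with a separating pair of edges but no separating edge.} The pair is unique, and it joins two curves of the kind counted by $a(t)$. Averaging over the exchange of the two edges and the exchange of the two sides gives
\[
\tfrac14\Big(a(t)^2+\tfrac{1-t}{1+t}\,a(-t)^2+a(t^2)+\tfrac{1+t}{1-t}\,a(t^2)\Big).
\]
The coefficient of $t^{13}$ is $\frac14(8-8+0+0)=0$.

\smallskip
\emph{Graphs with a separating edge.} The curve consists of $r\in\{1,2,3\}$ tails of genus $1$, attached to a curve of genus $3-r$ with no separating node. The case $r=1$ contributes $b(t)T(t)$, which has no term in $t^{13}$. The case $r=3$ contributes an even series. The case $r=2$ contributes
\[
\tfrac12\big(a(t)T(t)^2+a(-t)T(t^2)\big),
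\]
whose coefficient of $t^{13}$ is $\frac12(8-4)=2$.

\smallskip
The total is $0+0+2$, which proves Lemma~\ref{lem:euler}. \qed

\subsection{Fourteen marked points}

Let $\mathcal R$ be the subgroup of the Grothendieck group of Galois representations generated by the Tate twists of the eleven representations of Chenevier and Lannes. Write $e_c$ for the compactly supported Euler characteristic in the Grothendieck group. Ta\"\i bi \cite[Theorem~3]{Tai} proved the formula for $e_c(\cA_3,\V_\lambda)$ conjectured in \cite[Conjecture~7.1]{BFG}. For $|\lambda|\le14$ there are no Siegel cusp forms of degree $3$ of the corresponding weight. As noted in \cite[\S4.6]{BF}, the formula then gives
\begin{equation}\label{eq:A3}
e_c(\cA_3,\V_\lambda)\in\mathcal R\qquad\text{for }|\lambda|\le14 .
\end{equation}

\begin{proposition}\label{prop:fourteen}
The group $P_j(\cM_3,\V^{\otimes14})$ is admissible for $j=5,6$.
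\end{proposition}

\begin{proof}
When $g\le2$, or $g=3$ and $n\le13$, the argument of \S\ref{sec:induction} uses only base cases that are now established. So Theorem~\ref{thm:main} holds for these $(g,n)$. By Poincar\'e duality, all constituents of $H^\bullet(\ocM_{g,n})$ then lie in $\mathcal R$ if the dimension is at most $19$, and they are Tate if the dimension is at most $10$.

Each closed boundary stratum of $\ocM_{3,n}$, for $n\le14$, is finitely covered by a product of such spaces of total dimension at most $19$. At most one factor is not Tate. The weight spectral sequence therefore gives, modulo $\mathcal R$,
\[
e_c(\cM_{3,n})\equiv0\ \text{ for }n\le13,\qquad e_c(\ocM_{3,14})\equiv e_c(\cM_{3,14}).
\]
The class $e_c(\cM_{3,n})$ is $(-1)^ne_c(\cM_3,\V^{\otimes n})$ plus a $\Z[\L]$-combination of the analogous classes for smaller $n$. Hence $e_c(\ocM_{3,14})\equiv e_c(\cM_3,\V^{\otimes14})$.

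Since $14$ is even, we may replace $\cM_3$ by its open image in $\cA_3$. The complement is stratified by $\cM_2\times\cA_1$ and $\cA_1^3/\SS_3$. By Eichler--Shimura and \cite[Theorem~2.1]{Pet1}, the compactly supported cohomology of $\V^{\otimes a}$ on $\cA_1$ and on $\cM_2$ has constituents in $\mathcal R$ for $a\le14$, and these are Tate for $a\le9$. So the complement contributes an element of $\mathcal R$, and \eqref{eq:A3} gives $e_c(\ocM_{3,14})\in\mathcal R$.

By purity, there is no cancellation between different degrees. So every constituent of $H^\bullet(\ocM_{3,14})$ lies in $\mathcal R$. In degrees at most $20$, the bound on Hodge--Tate weights leaves only twists of the representations \eqref{eq:list}. Now apply \eqref{eq:sub}. No condition on cycles is required in degrees $19$ and $20$.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\subsection{Proof of Theorems~\ref{thm:main} and \ref{thm:cycles}}
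It remains to prove Proposition~\ref{prop:base} for $g\ge3$. By Corollary~\ref{cor:support}, we may assume $j\ge2g-1$. Then $g\le10$ and $n\le21-2g$. If $n=21-2g$, then $j=2g-1$ and $n$ is odd, so the group vanishes. We may therefore assume $n\le20-2g$. The cases $g=3$ and $n=13,14$ are Propositions~\ref{prop:thirteen} and \ref{prop:fourteen}.

In every other case, the table below gives a locus $Z$ that is contained in a closed $n$-good substack of $\cM_g$.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{|c|c|c||c|l|}
\hline
g&n&j&Z&\text{reference}\\ \hline
3,4&n\le12&\text{any}&\cM_g&\text{Lemma~\ref{lem:canonical}}\\ \hline
5&n\le8&\text{any}&\cM_5&\text{Lemma~\ref{lem:canonical}}\\ \hline
5&n=9,10&j\le11&\cM^1_{5,3}&\text{Lemma~\ref{lem:special}}\\ \hline
6&n\le8&\text{any}&\cM_6&\text{Proposition~\ref{prop:678}}\\ \hline
7&n\le2&\text{any}&\cM_7=\cM^1_{7,5}&\text{Proposition~\ref{prop:pentagonal}}\\ \hline
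7&3\le n\le6&j\le17&\cM^1_{7,4}&\text{Proposition~\ref{prop:678}}\\ \hline
8&n\le4&j\le20&\cM^2_{8,7}&\text{Proposition~\ref{prop:678}}\\ \hline
9&n\le2&j\le20&\cM^1_{9,5}&\text{Proposition~\ref{prop:pentagonal}}\\ \hline
10&n=0&j\le20&\cM^1_{10,5}&\text{Proposition~\ref{prop:pentagonal}}\\ \hline
\end{array}
\]
The bounds on $j$ come from $j+n\le20$. The loci $\cM^1_{5,3}$, $\cM^1_{7,4}$, $\cM^2_{8,7}$, and $\cM^1_{9,5}$ have Brill--Noether number $-1$, so they contain divisors \cite{EH}. In their rows $j\le3g-4$, so Corollary~\ref{cor:support}(b) applies. In the last row, Corollary~\ref{cor:support}(c) applies. In each case $P_j(\cM_g,\V^{\otimes n})$ is thus a quotient of the corresponding group for an $n$-good substack, and so it is admissible. \qed

\subsection{Proof of Corollary~\ref{cor:hodge}}
The coarse space of $\ocM_{g,n}$ is a finite quotient of a smooth projective variety \cite{BP}. So the Hodge numbers of $H^k(\ocM_{g,n})$ are the multiplicities of its Hodge--Tate weights. Both statements now follow from Theorem~\ref{thm:main}, since a twist of $S[w]$ has $|p-q|=w-1\ge11$ and $S[6,8]$ has weight $19$.

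Optimality follows from standard constructions with Siegel modular forms; compare \cite{FP}. The representation $S[6,8]$ occurs in $H^3_c(\cA_2,\V_{11,5})$, and not in the cohomology of the locus of products. By \eqref{eq:sub}, it occurs in $H^{19}(\ocM_{2,16})$. Hence $H^{13,6}(\ocM_{2,16})\ne0$, and (ii) fails in degree $19$.

There is a nonzero Siegel cusp form of degree $3$ corresponding to $\lambda=(8,4,4)$ \cite[\S4.6]{BF}. It is a section of the canonical bundle of $\cA_3$ tensored with a summand of the $16$th tensor power of the Hodge bundle. It therefore defines a nonzero square integrable holomorphic form of top degree on $\cM_{3,16}$. Hence $H^{22,0}(\ocM_{3,16})\ne0$, and (i) fails in degree $22$. \qed

\end{document}
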